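\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\GapSVP}{\mathsf{GapSVP}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\BPTIME}{\mathsf{BPTIME}}

\title{A Flatness Theorem for Branch-and-Cut and the Hardness of Learning Gomory Mixed Integer Cuts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Integer programming solvers owe much of their speed to Gomory mixed integer (GMI) cuts, and a polynomial number of training instances is known to suffice for tuning these cuts to an application. This leaves open what makes a small branch-and-cut tree possible, and whether the cuts that produce one can be learned efficiently. We prove a flatness theorem for branch-and-cut in which the logarithm of the size of the run takes the place of the dimension. If a convex set is proved free of integer points in $S$ steps, using arbitrary split cuts and arbitrary branching disjunctions, then every probability distribution on that set has half of its mass in a slab of width $\poly(\log S)$ in some integer direction. One distribution that is spread out in all integer directions therefore rules out every small tree. Our main application is to learning. Unless $\NP$ has randomized quasi-polynomial algorithms, no efficient learner can make branch-and-cut run in quasi-polynomial time, even when a single fixed GMI cut solves every instance at the root and the learner may use any cutting and branching policy. We also show that on ellipsoids, Lenstra's branching rule is quasi-polynomially competitive with the best branch-and-cut run on every instance, up to an arbitrarily small constant loss in the radius.
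\end{abstract}

\section{Introduction}\label{sec:intro}

Integer programs (IPs) are solved in practice by \emph{branch-and-cut} (B\&C). This algorithm partitions the feasible region into subproblems and tightens the linear programming (LP) relaxation of each one with \emph{cutting planes}. The \emph{Gomory mixed integer (GMI) cuts}~\cite{Gomory60} are among the most effective of these. There is one GMI cut for each vector $u$ of multipliers on the constraints, and the choice of $u$ can decide whether the search tree has one node or exponentially many.

It is natural to make this choice from data. Balcan, Prasad, Sandholm, and Vitercik~\cite{Balcan22} analyzed how the tree varies with $u$ and showed that the class of tree-size functions has polynomial pseudo-dimension. Multipliers that perform well on a large enough training set thus perform well on new instances. Their guarantee does not say which IPs admit a small tree, or whether good multipliers can be found in reasonable time. In this paper we give a geometric condition that every IP with a small tree must meet, and we use it to answer the second question in the negative.

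The condition concerns \emph{flatness}. Khinchine's theorem says that a convex body in $\R^n$ without integer points has width $\poly(n)$ in some integer direction. Lenstra's algorithm~\cite{Lenstra83} branches along such directions. We ask for a converse: if some run of B\&C is short, must the relaxation be much flatter than Khinchine's theorem promises? For the usual notion of width it need not be. The simplex
\begin{equation}\label{eq:simplex}
\Big\{x\in\R^n : x_i\ge \tfrac1{2n}\text{ for all }i,\ \textstyle\sum_i x_i\le n-\tfrac12\Big\}
\end{equation}
has width at least $n-1$ in every integer direction, and the $n$ cuts $x_i\ge1$ remove all of it. However, its width is attained only at exceptional points. Under any distribution on this simplex, some coordinate has mean below $1$. We show that the converse is true once width is measured by distributions.

The main obstacle is that cuts compound. One split removes only a thin slice of a wide body, but each cut enables further cuts, and a long sequence of them can wear the body down. Charging each cut for the slice it removes gives a bound that is only linear in the width. Our argument instead repeatedly discards a constant fraction of the search tree. Each time, the part of the body that remains becomes thinner. We show that the damage is confined to a few integer directions, and we undo it by fixing those directions to integer values.

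\subsection{Our contributions}

Our first main contribution (Sections~\ref{sec:geometry} and~\ref{sec:bc}) is the flatness theorem. A convex set is \emph{$w$-spread} if it carries one distribution that, in every integer direction, puts at most half of its mass in any interval of length $w$. Theorem~\ref{thm:main} shows that B\&C needs $2^{\Omega(w^{1/17})}$ steps to prove that such a set has no integer point. The run may branch on any integer disjunction and may add split cuts of any rank at any node. The bound does not depend on the d\nobreak imension, the number of constraints, or the size of the coefficients, and it allows continuous variables. A similar bound holds for any set that contains an ellipsoid of large lattice width.

Our second contribution (Section~\ref{sec:bc}) limits what any cut selection or branching policy can gain on ellipsoids, which are the relaxations arising in integer least squares. If the best B\&C run on an ellipsoid has size $S$, then always branching on the flattest direction, with no cuts, handles the ellipsoid scaled by $1-\varepsilon$ in $n^{\poly(\log S,1/\varepsilon)}$ nodes.

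Our third contribution (Section~\ref{sec:learning}) is that GMI cuts cannot be learned efficiently. We reduce the shortest vector problem to distinguishing IPs that are solved at the root by \emph{one} GMI cut from IPs on which \emph{every} B\&C run is long. Under standard assumptions, no polynomial-time algorithm can tell a run with one node and one cut from a best run of size $\exp(d^{\Omega(1/\log\log d)})$, where $d$ is the number of variables. Moreover, no efficient learner achieves quasi-polynomial running time on distributions for which a single vector of multipliers is perfect.

\subsection{Related research}

\paragraph{Learning to cut.} Sample complexity bounds are known for Chv\'atal-Gomory cuts~\cite{Balcan21} and GMI cuts~\cite{Balcan22}. Cheng and Basu~\cite{Cheng26} show that selection rules based on local scores can produce trees exponentially larger than the best ones. Closest to our application, Sharma~\cite{Sharma26} proves that optimizing the multipliers of one Chv\'atal-Gomory cut over a training set is $\NP$-hard. In that construction every tree has one or three nodes, and the learner must output a multiplier vector. Our gap is between one node and more than quasi-polynomially many, and the learner may output any policy.

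\paragraph{Finding cuts and short proofs.} It is $\NP$-hard to separate split cuts~\cite{Caprara03}, to find one disjunction that proves infeasibility~\cite{Mahajan10}, and to decide whether the Chv\'atal-Gomory closure is empty~\cite{Cornuejols16}. These results do not exclude that a slightly longer run is easy to find. G\"o\"os, Koroth, Mertz, and Pitassi~\cite{Goos20} prove that it is $\NP$-hard to distinguish formulas with polynomial-length cutting plane proofs from formulas that need exponential length. Their assumption is weaker than ours and their variables are binary, but their easy instances use polynomially many cuts where ours use one.

\paragraph{Lower bounds on tree size.} Branching on general disjunctions is studied in proof complexity under the name Stabbing Planes~\cite{Beame18}. Geometric counting arguments give exponential bounds for polytopes with exponentially many facets~\cite{Dadush20,Dey23}. For pure IPs of polynomial size, exponential bounds have been obtained for particular families from monotone circuit lower bounds~\cite{Pudlak97,Fleming26,Glaser24}. Covering by slabs gives polynomial bounds~\cite{Dantchev22}. In particular, Ball's plank theorem~\cite{Ball91} shows that a symmetric body of lattice width $w$ cannot be covered by fewer than $w$ splits. For ellipsoids, we raise the resulting bound on B\&C from $w$ to $2^{w^{\Omega(1)}}$. To our knowledge, no superpolynomial bound in terms of width alone was known.

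Our proof borrows three ideas. We split the tree at a balanced node, as in Spira's theorem~\cite{Spira71}. We restrict to lattice hyperplanes in flat directions, as in Lenstra's algorithm. We alternate between losing density and restoring it by fixing a few coordinates, as in lifting theorems for communication complexity~\cite{Goos17}.

\section{Notation and branch-and-cut background}\label{sec:background}

\paragraph{Integer functions.} We work in $\R^d$, where some or all of the coordinates are required to be integers. An \emph{integer function} is an affine function $g(x)=\pi^Tx+\pi_0$ with $(\pi,\pi_0)\in\Z^{d+1}$ and $\pi_i=0$ for every continuous variable $x_i$. The set $\{x: 0<g(x)<1\}$ is a \emph{split}. It contains no feasible point. Logarithms are in base $2$ unless another base is shown.

\paragraph{Cutting planes.} A \emph{split cut} for a convex set $K$ is a linear inequality that holds at all points of $K$ outside some split.

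\begin{definition}[GMI cut]\label{def:gmi}
Consider the constraints $Ax=b$, $x\ge0$, $x\in\Z^d$, and let $a_1,\dots,a_d$ be the columns of $A$. Given multipliers $u$, write $f_i$ and $f_0$ for the fractional parts of $u^Ta_i$ and $u^Tb$. The \emph{GMI cut} defined by $u$ is
\[
\sum_{i: f_i\le f_0}f_ix_i+\frac{f_0}{1-f_0}\sum_{i:f_i>f_0}(1-f_i)x_i\ge f_0 .
\]
\end{definition}

This is a split cut. Indeed, the equation $u^TAx=u^Tb$ can be written as $\sum_{f_i\le f_0}f_ix_i-\sum_{f_i>f_0}(1-f_i)x_i=f_0-g(x)$ for an integer function $g$, and the cut follows from either $g\le0$ or $g\ge1$.

\paragraph{Branch-and-cut.} A \emph{B\&C refutation} of a convex set $K$ is a binary tree with a relaxation at each node, starting with $K$ at the root. At each node, any number of split cuts are added in sequence. Then either the relaxation is empty and the node is a leaf, or the node branches on $g\le0$ and $g\ge1$ for an integer function $g$. The \emph{size} of the refutation is the number of nodes plus the number of cuts.

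This covers optimization as well. If B\&C maximizes $c^Tx$ with LP relaxation $\mathcal P$ and finds the optimal value $z^*$, then every leaf is infeasible or has LP value at most $z^*$. The run is therefore a refutation of $K=\{x\in\mathcal P: c^Tx>z^*\}$, whichever policies selected its nodes, branches, and cuts.

\paragraph{Partition trees.} It is convenient to treat branching and cutting alike. Consider a binary tree in which the root has \emph{cell} $\R^d$, and each internal node divides its cell between its children by a closed halfspace and its complement. This is a \emph{partition tree for $K$} if, for each leaf cell $C$, the set $C\cap K$ is contained in a split. It may be empty.

A B\&C refutation of size $S$ yields a partition tree with $S$ leaves. A cut divides the current cell in two, and the side that violates the cut becomes a leaf. A branch divides the cell into the parts $g\le0$, $g\ge 1$, and $0<g<1$, and the last of these becomes a leaf.

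\paragraph{Width and spread.} The \emph{lattice width} of a bounded set $D\subseteq\R^\ell$ is the infimum over nonzero $\pi\in\Z^\ell$ of $\sup_{x,y\in D}\pi^T(x-y)$. By Dirichlet's approximation theorem, a bounded set inside a hyperplane has lattice width $0$. We use the flatness theorem in the following form~\cite{Kannan88}: there is a constant $c_0\ge1$ such that every convex body in $\R^\ell$ of lattice width greater than $c_0\ell^2$ contains an integer point.

\begin{definition}[Spread]\label{def:spread}
A convex set $K$ is \emph{$w$-spread} if there is a random point $X\in K$ such that every integer function $g$ satisfies one of the following: (1) $g$ has a constant integer value on $K$, or (2) $\Pr[g(X)\in I]\le\frac12$ for every interval $I$ of length $w$.
\end{definition}

The first case accommodates equality constraints. To verify the second, we will use the fact that a log-concave density on $\R$ with variance $\sigma^2$ is at most $1/\sigma$ everywhere~\cite{Lovasz07}.

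\section{Geometry of spread relaxations}\label{sec:geometry}

This section contains four geometric lemmas that do not involve B\&C. The first shows that in a spread set, a subset of substantial mass can be thin in only a few integer directions. The other three show how to pass to one side of a cell and how to move a thin set onto lattice hyperplanes.

Fix $V>0$. We say that a list $g_1,\dots,g_r$ of affine functions is \emph{pinned} on a set $A$ if for each $i$ there are reals $\lambda_{ij}$ such that $g_i+\sum_{j<i}\lambda_{ij}g_j$ varies by at most $V$ on $A$. The list is \emph{independent} if no nontrivial linear combination of it is constant on $K$. We count multisets with multiplicity.

\begin{lemma}\label{lem:sample}
Let $J$ be a sufficiently large integer, $R=J^2$, and $k=J^3$. If $K$ is $w$-spread, then there is a finite multiset $\Omega\subseteq K$ with the following property. If $1\le r\le R$ and an independent list of $r$ integer functions is pinned on $A\subseteq\Omega$, then
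\[
|A|/|\Omega|\le (2rkV/w)^r+2^{1-k/10}.
\]
\end{lemma}

\begin{proof}
Let $X_1,X_1',\dots,X_k,X_k'$ be independent copies of the point $X$ from Definition~\ref{def:spread}, and let $U_1,\dots,U_k$ be independent and uniform on $[0,1]$. Define
\[
Y=\frac1k\sum_{i=1}^k\big(U_iX_i+(1-U_i)X_i'\big)\in K .
\]
Fix an independent list $G=(g_1,\dots,g_r)$ of integer functions and put $\Delta_i=G(X_i)-G(X_i')\in\R^r$. For every nonzero $\pi\in\Z^r$, the integer function $\pi^TG$ is not constant on $K$, so $\Pr[|\pi^T\Delta_i|>w/2]\ge\frac12$. Each of these events is a union of two halfspaces of $\R^r$. They therefore induce at most $\Pi=(2k+1)^{2r+2}$ subsets of any $2k$ points. By the $\varepsilon$-net theorem~\cite{Blumer89}, $k$ samples hit all of them except with probability at most $2\Pi\,2^{-k/6}$, which is at most $2^{-k/10}$ for large $J$.

Condition on values of the $X_i$ and $X_i'$ for which all of these events are hit. The set $\{\pm\Delta_i\}$ then has positive lattice width, so it spans $\R^r$. Reorder so that $\Delta_1,\dots,\Delta_r$ have the largest absolute determinant $\eta$ among all $r$-tuples. By Cramer's rule, every $\Delta_i$ is a combination of these $r$ vectors with coefficients in $[-1,1]$. Minkowski's theorem on linear forms gives a nonzero $\pi\in\Z^r$ with $|\pi^T\Delta_i|\le\eta^{1/r}$ for all $i\le r$. Hence $|\pi^T\Delta_i|\le r\eta^{1/r}$ for all $i\le k$, and so $\eta\ge(w/2r)^r$.

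Now condition also on $U_{r+1},\dots,U_k$. Then $G(Y)$ is uniform on a parallelepiped of volume at least $(w/2rk)^r$. Let $B$ be any set defined by $r$ conditions of the form $g_i+\sum_{j<i}\lambda_{ij}g_j\in I_i$, with intervals $I_i$ of length $V$. These conditions confine $G$ to a parallelepiped of volume $V^r$. Therefore $\Pr[Y\in B]\le(2rkV/w)^r+2^{-k/10}$.

Every such $B$ is an intersection of at most $2R$ halfspaces of $\R^d$, and these sets form a class of finite VC dimension. By uniform convergence~\cite{Vapnik71}, there is a finite sample $\Omega$ of $Y$ on which all of their frequencies are within $2^{-k/10}$ of their probabilities.
\end{proof}

The next lemma places a slightly shrunken part of a point set entirely inside or entirely outside a given cell. It leaves a margin $tP'$ around each point, and $P'$ contains half of the original points.

\begin{lemma}\label{lem:side}
Let $Z$ be a nonempty finite multiset in $\R^d$, $P=\conv Z$, and $0<t<\frac13$. Let $C$ be an intersection of at most $S$ open or closed halfspaces. Then there are a point $p_0\in P$, a multiset $Z'\subseteq Z$ with $|Z'|\ge|Z|/(2S)$, and a polytope $P'\subseteq P$ that contains $Z'$ and at least half of $Z$, such that
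\[
(1-3t)\conv Z'+2t\,p_0+tP'
\]
is either contained in $C$ or disjoint from $C$.
\end{lemma}

\begin{proof}
Let $\bar z$ be the mean of $Z$. For $z\in Z$, let $P_z=(1-3t)z+2t\bar z+tP$. If $P_z\subseteq C$ for at least half of the points $z$, let $Z'$ consist of those points, and take $p_0=\bar z$ and $P'=P$.

Otherwise, the complement $\mathcal H$ of one of the halfspaces defining $C$ meets $P_z$ for at least $|Z|/(2S)$ points $z$. Write $\mathcal H$ as $\{a^Tx\ge\theta\}$ or $\{a^Tx>\theta\}$. Let $p_0$ maximize $a^Tx$ over $P$, and put $M=a^Tp_0$ and $\beta=M-a^T\bar z\ge0$. Then
\begin{equation}\label{eq:max}
\max_{x\in P_z}a^Tx=(1-3t)a^Tz+3tM-2t\beta .
\end{equation}
Let $P'=\{x\in P: a^Tx\ge M-2\beta\}$. By Markov's inequality, $P'$ contains at least half of $Z$. Let $Z'$ consist of the points $z\in Z$ that lie in $P'$ and for which $P_z$ meets $\mathcal H$. Both conditions are lower bounds on $a^Tz$, so one implies the other, and $|Z'|\ge|Z|/(2S)$. For $z\in Z'$ and $p\in P'$, the value of $a^Tx$ at $(1-3t)z+2tp_0+tp$ is at least the quantity in Equation~\eqref{eq:max}. All of these points lie in $\mathcal H$, and so does their convex hull.
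\end{proof}

For a convex body $D\subseteq\R^\ell$, let $\|\cdot\|_D$ be the norm whose unit ball is $D-D$. A set has \emph{$D$-radius at most $\lambda$} if it lies in a ball of radius $\lambda$ in this norm, with any center. In dimension $0$, every set has radius $0$. The following lemma keeps the radius small when one coordinate is added, at a cost that does not depend on $\ell$.

\begin{lemma}\label{lem:fit}
Let $D\subseteq\R^{\ell+1}$ be a convex body and $U\subseteq D$ a finite multiset. Let $D'$ and $U'$ be their projections onto the first $\ell$ coordinates. Suppose that $U'$ has $D'$-radius at most $\lambda\le\frac12$ and that $1/\delta$ is a positive integer. Then some part of $U$ of size at least $\delta|U|$ has $D$-radius at most $\lambda+\delta$.
\end{lemma}

\begin{proof}
Let $o$ be the center of the ball containing $U'$, and let $e$ be a multiple of the last unit vector with $\|e\|_D=1$. Since $D-D$ projects onto $D'-D'$, each $u\in U$ can be written as $u=(o,0)+v_u+\tau_ue$ with $\|v_u\|_D\le\lambda$. Any two points of $D$ are at distance at most $1$, so the numbers $\tau_u$ lie in an interval of length $1+2\lambda\le2$. Divide this interval into $1/\delta$ equal pieces and keep the piece containing the most points. If $\tau$ is its midpoint, the points we keep are within $\lambda+\delta$ of $(o,0)+\tau e$.
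\end{proof}

Finally, a wide margin can move all points of a set of small radius to the same integer point, by a correction that is affine.

\begin{lemma}\label{lem:round}
Let $P'\subseteq\R^d$ be a polytope, $H:\R^d\to\R^\ell$ an affine map with $\ell\ge1$, and $t>0$. Suppose that $D=H(P')$ has lattice width greater than $4c_0\ell^3/t$, and that $U\subseteq\R^\ell$ has $D$-radius at most $t/(8\ell)$. Then there are $z\in\Z^\ell$ and an affine map $L:\R^\ell\to\R^d$ such that $L(u)\in P'$ and $u+tH(L(u))=z$ for all $u\in U$.
\end{lemma}

\begin{proof}
Choose $q_0,\dots,q_\ell\in P'$ whose images span a simplex $\Sigma\subseteq D$ of maximum volume. Let $\beta_0,\dots,\beta_\ell$ be the barycentric coordinates for $\Sigma$, and let $\sigma_0$ be its centroid. Maximality gives $|\beta_i|\le1$ on $D$, so each $\beta_i$ is $2$-Lipschitz in $\|\cdot\|_D$. Since $\beta_i(\sigma_0)=1/(\ell+1)$, the simplex $\Sigma$ contains the ball of radius $1/(4\ell)$ around $\sigma_0$.

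Let $o$ be the center of the ball containing $U$. The lattice width of $D-D$ is twice that of $D$, so a ball of radius $t/(8\ell)$ has lattice width greater than $c_0\ell^2$. By the flatness theorem, some $z\in\Z^\ell$ is within $t/(8\ell)$ of $o+t\sigma_0$. For each $u\in U$, the point $\sigma(u)=(z-u)/t$ is then within $1/(4\ell)$ of $\sigma_0$, and so it lies in $\Sigma$. The map $L(u)=\sum_i\beta_i(\sigma(u))\,q_i$ satisfies $L(u)\in P'$ and $H(L(u))=\sigma(u)$, as required.
\end{proof}

\section{Structure and size of branch-and-cut}\label{sec:bc}

We now show that a spread set has no small B\&C refutation. The proof follows a shrinking sequence of polytopes inside $K$. Each is an affine image of the convex hull of part of the multiset $\Omega$ from Lemma~\ref{lem:sample}. Each round has three steps.
\begin{enumerate}
\setlength\itemsep{0em}
\item Using Lemma~\ref{lem:side}, we discard a third of the leaves that the current polytope meets.
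\item Using Lemma~\ref{lem:fit}, we collect the integer directions that have become thin. Lemma~\ref{lem:sample} shows that there are few of them over all rounds.
\item Using Lemma~\ref{lem:round}, we fix these directions to integer values.
\end{enumerate}
After $O(\log S)$ rounds the polytope lies in one leaf, and every integer function is either integral or wide on it. No split contains such a polytope.

\begin{theorem}\label{thm:main}
There is an absolute constant $C_0$ such that the following holds. If a $w$-spread convex set $K$ has a B\&C refutation of size $S$, or more generally a partition tree with $S$ leaves, then
\[
w\le C_0(\log 2S)^{17}.
\]
\end{theorem}

\begin{proof}
Let $J=\max\{J_0,\lceil\log_{3/2}S\rceil\}$ for a large constant $J_0$, and set
\[
R=J^2,\quad k=J^3,\quad t=\frac1{6J},\quad \delta=\frac{t}{8R^2},\quad Q=\frac2\delta,\quad W=\frac{4c_0R^3}{t},\quad V=2W .
\]
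Then $Q=96J^5$ and $V=48c_0J^7$, so $8QRkV=O(J^{17})$. We assume that $w\ge8QRkV$ and derive a contradiction.

Let $\Omega$ be given by Lemma~\ref{lem:sample}. Since $2S\le2^J$, for large $J_0$ we have
\[
(2RkV/w)^R+2^{1-k/10}\le(4Q)^{-R}+2^{1-k/10}<(2Q)^{-R}\le(2S)^{-J}Q^{-R}.
\]
Consequently,
\begin{equation}\label{eq:few}
\text{if $R$ independent integer functions are pinned on $A\subseteq\Omega$, then }|A|<(2S)^{-J}Q^{-R}|\Omega| .
\end{equation}

From now on we work inside the affine hull of $K$, with any of its points as the origin. By Definition~\ref{def:spread}, every constant integer function has an integer value. The linear parts of the integer functions form a lattice, because a function with a sufficiently small nonzero linear part satisfies neither case of that definition. Call an independent list of integer functions \emph{primitive} if every integer function in the span of the list and the constant $1$ is an integer combination of them. We say that $g$ is \emph{new} for a list if it is outside this span. If the list is primitive and the integer function $g$ is new, then a lattice basis extension gives an integer function $h$ with two properties. Appending $h$ keeps the list primitive, and $g$ is a nonzero integer multiple of $h$ plus an integer combination of the list and $1$.

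\medskip\noindent\emph{The invariant.} After $j\le J$ rounds we have a multiset $A\subseteq\Omega$, a list $g_1,\dots,g_r$ of integer functions with $r<R$, and an affine map $T$. With $P=\conv T(A)$, they satisfy the following.
\begin{enumerate}
\setlength\itemsep{0em}
\item[(I1)] The list is primitive and pinned on $A$, and $|A|\ge(2S)^{-j}Q^{-r}|\Omega|$.
\item[(I2)] There is no new integer function $g$ for which $g_1,\dots,g_r,g$ is pinned on at least half of $A$.
\item[(I3)] $T(y)=(1-3t)^jy+v_0+\sum_{i=1}^rg_i(y)v_i$ for some vectors $v_i$. Moreover, $P\subseteq K$, and each $g_i$ has a constant integer value on $P$.
\item[(I4)] $P$ meets at most $(2/3)^jS$ leaf cells.
\end{enumerate}
For $j=0$, take $A=\Omega$, the empty list, and the identity map. Here (I2) follows from Lemma~\ref{lem:sample} with $r=1$.

We record one consequence of the invariant. By (I3), for any affine $g$ we have $g\circ T=s\,(g+\sum_i\lambda_ig_i)+\lambda_0$ for some reals $\lambda_i$, where $s=(1-3t)^j\ge\frac12$. So (I2) implies that
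\begin{equation}\label{eq:wide}
\text{every new integer function varies by more than $W$ on $T(A^\circ)$}
\end{equation}
whenever $A^\circ$ contains at least half of $A$.

Suppose that $P$ meets only one leaf cell. Then $P$ is contained in a split $\{0<g<1\}$. If $g$ is new, this contradicts~\eqref{eq:wide}, since $W\ge1$. If $g$ is not new, then it has a constant integer value on $P$ by (I1) and (I3), which is again a contradiction. By (I4), this case occurs at the latest when $j=J$. It therefore remains to carry out a round when $j<J$ and $P$ meets at least two leaf cells.

\medskip\noindent\emph{Step 1: discarding leaves.} Mark the leaves whose cells meet $P$. Some node has between one third and two thirds of the marked leaves in its subtree. Its cell $C$ is an intersection of at most $S$ halfspaces. Apply Lemma~\ref{lem:side} to $C$ and $Z=T(A)$. We obtain $p_0\in P$, a multiset $A_0\subseteq A$ with $|A_0|\ge|A|/(2S)$, and a polytope $P'\subseteq P$ containing $T(A_0)$ and at least half of $T(A)$. The convex set
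\[
P^+=(1-3t)\conv T(A_0)+2t\,p_0+tP'\subseteq P
\]
is contained in $C$ or disjoint from it. It therefore meets at most $(2/3)^{j+1}S$ leaf cells.

\medskip\noindent\emph{Step 2: collecting thin directions.} We construct integer functions $h_1,h_2,\dots$ and multisets $A_0\supseteq A_1\supseteq\cdots$. Writing $H_\ell=(h_1,\dots,h_\ell)$ and $D_\ell=H_\ell(P')$, we maintain the following.
\begin{enumerate}
\setlength\itemsep{0em}
\item[(a)] The list $g_1,\dots,g_r,h_1,\dots,h_\ell$ is primitive and pinned on $A_\ell$, and $|A_\ell|\ge Q^{-\ell}|A_0|$.
\item[(b)] $H_\ell(T(A_\ell))$ has $D_\ell$-radius at most $\ell\delta$.
\end{enumerate}
Both hold for $\ell=0$. Whenever the extended list is independent and $\ell\ge1$, every nonzero integer combination of the $h_i$ is new for $g_1,\dots,g_r$. Since $P'$ contains half of $T(A)$, it follows from~\eqref{eq:wide} that $D_\ell$ has lattice width at least $W$. In particular, $D_\ell$ is a convex body.

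If (I2) holds for $A_\ell$ and the extended list, we stop. Otherwise, some new integer function can be appended so that the list is pinned on at least half of $A_\ell$. Replace this function by one, $h_{\ell+1}$, that keeps the list primitive. The replacement subtracts a combination of earlier functions and divides by a nonzero integer, so the list is still pinned on the same half. Now apply Lemma~\ref{lem:fit} to the image of that half under $H_{\ell+1}\circ T$, with $D=D_{\ell+1}$ and $\lambda=\ell\delta\le\frac12$. This gives $A_{\ell+1}$ with $|A_{\ell+1}|\ge\frac\delta2|A_\ell|=|A_\ell|/Q$, and (a) and (b) continue to hold.

By (I1) and (a), we have $|A_\ell|\ge(2S)^{-(j+1)}Q^{-(r+\ell)}|\Omega|$. In view of~\eqref{eq:few}, the process stops while $r+\ell<R$. Fix this final $\ell$.

\medskip\noindent\emph{Step 3: fixing the thin directions.} For $y\in A_\ell$, let $u(y)=(1-3t)H_\ell(T(y))+2tH_\ell(p_0)$. Suppose that $\ell\ge1$. By (b), these points have $D_\ell$-radius at most $\ell\delta\le t/(8\ell)$. The lattice width of $D_\ell$ is at least $W>4c_0\ell^3/t$. So Lemma~\ref{lem:round} provides $z\in\Z^\ell$ and an affine map $L$. If $\ell=0$, let $L$ instead be any constant map into $P'$. Define
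\[
T'(y)=(1-3t)\,T(y)+2t\,p_0+t\,L(u(y)).
\]

We claim that $A_\ell$, the extended list, and $T'$ satisfy the invariant for $j+1$. Step~2 gives (I1) and (I2). We have $\conv T'(A_\ell)\subseteq P^+\subseteq P$, which gives (I4) and shows that the $g_i$ keep their integer values. For $y\in A_\ell$ we have $H_\ell(T'(y))=u(y)+tH_\ell(L(u(y)))=z$, so the $h_i$ also have constant integer values. Finally, by (I3), $u(y)$ is an affine function of the values $g_i(y)$ and $h_i(y)$. Hence $T'$ has the form required by (I3). This completes the round and the proof.
\end{proof}

The hypothesis of Theorem~\ref{thm:main} can be replaced by an ordinary width condition on an inscribed ellipsoid. The reason is that a tree with few leaves also refutes a polyhedron much larger than the ellipsoid.

\begin{corollary}\label{cor:ellipsoid}
Let $K$ contain an ellipsoid $E$ of the same dimension. Suppose that every integer function either has a constant integer value on $K$ or varies by at least $w$ on $E$. If $K$ has a B\&C refutation of size $S$, then $w=O((\log2S)^{18})$.
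\end{corollary}

\begin{proof}
Choose coordinates on the affine hull of $K$ in which $E$ is the unit ball, and consider the partition tree of the refutation. If a leaf has cell $C$ and split $\{0<g<1\}$, then the convex sets $C\cap\{g\le0\}$ and $C\cap\{g\ge1\}$ are disjoint from $E$. Each of them lies in a halfspace $\{a^Tx\ge1\}$ with $\|a\|_2=1$. Let $K'$ be the complement of the union of these $2S$ halfspaces. The same tree is a partition tree for $K'$.

Let $\sigma=(2\ln 20S)^{-1/2}$. A Gaussian vector with distribution $N(0,\sigma^2I)$ lies in $K'$ with probability at least $1-2Se^{-1/(2\sigma^2)}=0.9$. Let $X$ be this vector conditioned on lying in $K'$. The gradient of a nonconstant integer function $g$ has length at least $w/2$. So $g(X)$ falls in an interval of length $\sigma w/2$ with probability at most $1/(0.9\sqrt{2\pi})<\frac12$. Thus $K'$ is $(\sigma w/2)$-spread, and Theorem~\ref{thm:main} applies.
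\end{proof}

This bound is tight up to the exponent. The ball of diameter $w$ around $(\frac12,\dots,\frac12)$ in dimension $n>w^2$ has lattice width $w$, and branching once on each of $\lfloor w^2\rfloor+1$ variables refutes it with $2^{O(w^2)}$ nodes.

Theorem~\ref{thm:main} also applies directly to very simple IPs. The proofs of the remaining two results of this section are in Appendix~\ref{app:bc}.

\begin{corollary}\label{cor:knapsack}
Let $U=\lceil\sqrt n\rceil$, let $q$ be a prime between $2^n(U+1)^n$ and twice this number, and let $a_1,\dots,a_n,b$ be independent and uniform in $\{0,\dots,q-1\}$. With probability $1-2^{-\Omega(n)}$, the system
\[
a^Tx-qy=b,\qquad x\in\{0,\dots,U\}^n,\qquad y\in\Z
\]
is infeasible and every B\&C refutation of its LP relaxation has size $2^{\Omega(n^{1/34})}$.
\end{corollary}

Read in the other direction, Corollary~\ref{cor:ellipsoid} says that a short refutation supplies a flat direction in every lattice section. This yields a guarantee for a fixed branching policy. Let $E\subseteq\R^n$ be an ellipsoid, with all variables integer and $n\ge2$, and let $E_\varepsilon$ be $E$ scaled by $1-\varepsilon$ about its center. In \emph{Lenstra's rule}, each node is an affine subspace $F$, and the root is $\R^n$. The rule selects the integer function $g$, nonconstant on $F$, that varies least on $E\cap F$. It creates a child $F\cap\{g=i\}$ for each integer $i$ such that this subspace meets $E_\varepsilon$.

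\begin{theorem}\label{thm:lenstra}
If the interior of $E$ has a B\&C refutation of size $S$, then for every $\varepsilon\in(0,1)$, Lenstra's rule proves that $E_\varepsilon$ has no integer point using $n^{\poly(\log 2S,\,1/\varepsilon)}$ nodes.
\end{theorem}

For example, consider minimizing $\|Ax-b\|_2$ over $\Z^n$, where $A$ has full column rank. If any policy proves optimality in $S$ steps, then Lenstra's rule certifies $1-\varepsilon$ times the optimal value with quasi-polynomial overhead.

\section{Computational limits on learning for B\&C}\label{sec:learning}

We now apply Theorem~\ref{thm:main} to the learning problem of~\cite{Balcan22}. A learner draws IPs from a distribution $\mathcal D$. We give it more freedom than is usual: it may output any \emph{policy}, that is, any program that reads an IP and tells B\&C which split cuts to add and which disjunctions to branch on. We also make the distribution as favorable as possible. Call an IP in equality form a \emph{one-cut IP} if some GMI cut makes its LP relaxation infeasible, so that B\&C stops at the root. Call $\mathcal D$ a \emph{one-cut distribution} if the same multipliers $u$, with entries in $[0,1)$, do this for every IP in its support.

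Our starting point is the shortest vector problem. An instance of $\GapSVP_\gamma$ consists of a matrix $B\in\Z^{m\times n}$ with independent rows and a rational $\tau\ge1$. It is a \emph{yes} instance if some nonzero vector of the lattice generated by the rows has Euclidean length at most $\tau$. It is a \emph{no} instance if all nonzero lattice vectors are longer than $\gamma\tau$. We use the following result, which builds on work of Khot~\cite{Khot05}.

\begin{theorem}[Haviv and Regev~\cite{Haviv12}]\label{thm:svp}
Consider instances of $\GapSVP_\gamma$ of encoding length $\poly(n)$. For $\gamma=2^{\sqrt{\log n}}$, the problem is $\NP$-hard under randomized quasi-polynomial-time reductions. Unless $\NP\subseteq\bigcap_{\delta>0}\BPTIME(2^{n^\delta})$, there is a $c>0$ such that the problem has no randomized polynomial-time algorithm for $\gamma=n^{c/\log\log n}$.
\end{theorem}

In our reduction, a short lattice vector supplies the multipliers of the cut, and the absence of short vectors makes the relaxation spread. The use of a short dual vector to certify infeasibility is classical~\cite{Hastad88}, as is the use of a random linear map to pass between norms~\cite{Regev06}.

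\begin{theorem}\label{thm:reduction}
Let $\gamma=\gamma(n)\le2^n$ be a positive integer computable in time $\poly(n)$. There is a randomized polynomial-time algorithm that maps an instance of $\GapSVP_\gamma$ to a pure IP in equality form with $\Theta(n)$ variables and a bounded LP relaxation $K$, such that for all large $n$:
\begin{enumerate}
\setlength\itemsep{0em}
\item A yes instance is mapped to a one-cut IP with probability at least $0.4$.
\item A no instance is mapped to an IP for which $K$ is $\Omega(\gamma/\sqrt{\log n})$-spread with probability at least $0.99$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $N=C_1n$ for a large constant $C_1$, and let $G\in\Z^{n\times N}$ have independent entries uniform in $\{-n,\dots,n\}$. We first claim that with probability at least $0.99$,
\begin{equation}\label{eq:anti}
\text{for all $v\ne0$, every interval of length $n\|v\|_2/10$ contains at most half of the entries of $v^TG$.}
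\end{equation}
To see this, fix a unit vector $v$ and a column $G_j$. Add independent noise, uniform on $[-\frac12,\frac12]$, to each entry of $G_j$. This changes $v^TG_j$ by at most $\sqrt n/2$ and makes it log-concave with variance at least $n^2/3$. So $v^TG_j$ lies in a given interval of length $n/10$ with probability at most $(n/10+\sqrt n)\sqrt3/n\le\frac14$. Slabs in $\R^n$ have VC dimension $O(n)$, so uniform convergence~\cite{Vapnik71} gives~\eqref{eq:anti} when $C_1$ is large.

\medskip\noindent\emph{The construction.} Let $F=BG\in\Z^{m\times N}$. If~\eqref{eq:anti} holds, the rows of $F$ are independent. If they are dependent, we output a fixed feasible IP. Otherwise, let $\Lambda$ be an integer between $n\tau\sqrt{2\ln(200N)}$ and twice this number, and set
\[
\Delta=\det(FF^T),\qquad M=4\gamma N^2\Delta,\qquad q=8\Lambda M,\qquad \kappa=1+\max_{i,j}|F_{ij}| .
\]
Choose $\xi\in\{0,1\}^m$ uniformly. The IP has nonnegative integer variables $s\in\Z$, $y\in\Z^N$, and $x\in\Z^m$, an arbitrary objective, and constraints
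\begin{equation}\label{eq:ip}
s+\sum_{j=1}^Ny_j=M,\qquad Fy-qx=\frac q2\,\xi-q\kappa\mathbf 1 .
\end{equation}
All of the data are integers of polynomial length. The equations determine $s$ and $x=Fy/q-\xi/2+\kappa\mathbf 1$ from $y$, and $x\ge0$ holds automatically. So $K$ is an affine image of the simplex $\{y\ge0:\sum_jy_j\le M\}$.

\medskip\noindent\emph{Yes instances.} Let $\pi^TB$ be a shortest nonzero lattice vector. Some entry of $\pi$ is odd, so $\pi^T\xi$ is odd with probability $\frac12$. By Hoeffding's inequality and a union bound, $\|\pi^TF\|_\infty\le\Lambda$ with probability at least $0.99$. With probability at least $0.4$, both events occur and~\eqref{eq:anti} holds.

In that case, give multiplier $\Lambda/q$ to the first equation in~\eqref{eq:ip} and multipliers $\pi/q$ to the others. The aggregated equation is
\[
\frac\Lambda q\,s+\sum_{j=1}^N\frac{\Lambda+(\pi^TF)_j}{q}\,y_j-\pi^Tx=\frac18+\frac{\pi^T\xi}{2}-\kappa\,\pi^T\mathbf 1 .
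\]
Thus $f_0=\frac58$. The coefficients of $x$ are integers, and those of $s$ and $y$ lie in $[0,\frac1{4M}]$. The left-hand side of the GMI cut is therefore at most $\frac14$ on $K$, while its right-hand side is $\frac58$. So the cut makes the relaxation infeasible. Since the data are integers, we may replace the multipliers by their fractional parts without changing the cut.

\medskip\noindent\emph{No instances.} Suppose that~\eqref{eq:anti} holds, and let $w=n\gamma\tau/(160\Lambda)$. Then $w=\Omega(\gamma/\sqrt{\log n})$ and $w\le\gamma$. Let $X$ be the point of $K$ with
\[
y=\frac M2\,e_i+\frac M{2N}\,U,
\]
where $i$ is uniform in $\{1,\dots,N\}$ and $U$ is independent and uniform in $[0,1]^N$. After eliminating $s$ and dropping an integer constant, any integer function on $K$ has the form $g=\zeta^Ty+\pi^Tx$ with $\zeta\in\Z^N$ and $\pi\in\Z^m$. There are two cases.

First, suppose that $\zeta$ is in the row space of $F$. Then $\zeta^T=\rho^TF$ with $\rho=(FF^T)^{-1}F\zeta\in\frac1\Delta\Z^m$, so $q\rho$ is a vector of even integers. On $K$ we have $\zeta^Ty=q\rho^T(x+\xi/2-\kappa\mathbf 1)$. Hence $g$ equals $\tilde\pi^Tx$ plus an integer, where $\tilde\pi=\pi+q\rho\in\Z^m$. If $\tilde\pi=0$, then $g$ has a constant integer value. Otherwise $v^T=\tilde\pi^TB$ is a lattice vector longer than $\gamma\tau$. Conditioned on $U$, the value $g(X)$ is a constant plus $(v^TG)_i/(16\Lambda)$. Since $16\Lambda w\le n\|v\|_2/10$, property~\eqref{eq:anti} shows that $g(X)$ falls in any interval of length $w$ with probability at most $\frac12$.

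Second, suppose that $\zeta$ is not in the row space of $F$. The Gram determinant of $\zeta$ together with the rows of $F$ is a positive integer, so the distance from $\zeta$ to the row space is at least $\Delta^{-1/2}$. On $K$, the function $g$ is a constant plus $\varphi^Ty$, where $\varphi^T=\zeta^T+\pi^TF/q$. Hence $|\varphi_j|\ge(N\Delta)^{-1/2}$ for some $j$. Conditioned on everything except $U_j$, the value $g(X)$ is uniform on an interval of length at least $M/(2N^{3/2}\Delta^{1/2})\ge2w$. So the required bound holds in this case too, and $K$ is $w$-spread.
\end{proof}

Together with Theorem~\ref{thm:main}, this gives our main result on learning. Running times are measured in the encoding length of the IPs.

\begin{theorem}\label{thm:learning}
The following hold for pure IPs with $d$ variables.
\begin{enumerate}
\setlength\itemsep{0em}
\item Unless $\NP\subseteq\BPTIME(2^{\poly(\log n)})$, there is no quasi-polynomial-time learner that, on every one-cut distribution $\mathcal D$, produces a policy with which B\&C solves a fresh IP from $\mathcal D$ in quasi-polynomial time with probability at least $\frac12$.
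\item Unless $\NP\subseteq\bigcap_{\delta>0}\BPTIME(2^{n^\delta})$, there is a $c>0$ such that no randomized polynomial-time algorithm distinguishes one-cut IPs from IPs that have no B\&C refutation of size at most $\exp(d^{c/\log\log d})$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorems~\ref{thm:main} and~\ref{thm:reduction}, with probability at least $0.99$ a no instance is mapped to an IP all of whose refutations have size at least
\begin{equation}\label{eq:size}
\exp\Big(\Omega\big((\gamma/\sqrt{\log n})^{1/17}\big)\Big).
\end{equation}

For the first part, take $\gamma=\lfloor2^{\sqrt{\log n}}\rfloor$, so that~\eqref{eq:size} exceeds every quasi-polynomial in $n$. Given an instance of $\GapSVP_\gamma$, construct the IP and run the learner on the distribution concentrated on it. Then run B\&C with the resulting policy, and accept if it proves infeasibility with both stages inside their time bounds. A yes instance is accepted with probability at least $0.2$, and a no instance with probability at most $0.01$. Repeating this test decides $\GapSVP_\gamma$ in randomized quasi-polynomial time, and Theorem~\ref{thm:svp} applies.

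For the second part, take $\gamma=\lfloor n^{c'/\log\log n}\rfloor$ with $c'$ from Theorem~\ref{thm:svp}. Since $d=\Theta(n)$, the bound~\eqref{eq:size} exceeds $\exp(d^{c/\log\log d})$ for $c=c'/20$ and large $n$. A distinguishing algorithm would decide $\GapSVP_\gamma$ by the same repetition.
\end{proof}

The pseudo-dimension bound of~\cite{Balcan22} is polynomial for the IPs in~\eqref{eq:ip}, so the obstacle to learning is purely computational. It also does not come from restricting the learner to one cut, to the root, or to GMI cuts.

\section{Conclusions}

We showed that B\&C can be fast only when every distribution on the region it must eliminate is flat in some integer direction, with a width that is polylogarithmic in the size of the run. This gives a geometric method for proving exponential lower bounds that applies to all cutting and branching policies at once. It implies that on ellipsoids one classical branching rule is nearly optimal, up to a small loss in the radius. It also implies that, under standard complexity assumptions, GMI cuts cannot be learned efficiently even when one cut is enough.

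Our results have limitations that suggest further questions. A binary variable has width at most $1$, so Theorem~\ref{thm:main} concerns general integer variables, and we do not know whether the gap in Theorem~\ref{thm:learning} holds for binary programs. Our complexity assumptions are inherited from Theorem~\ref{thm:svp} and are stronger than $\mathsf P\ne\NP$. Any hardness of $\GapSVP$ for a factor $n^{\Omega(1)}$ would raise the gap to $\exp(d^{\Omega(1)})$ by the same reduction. We have not optimized the exponent $17$. Finally, Corollary~\ref{cor:ellipsoid} fails if the ellipsoid is replaced by the simplex~\eqref{eq:simplex}, and we leave open whether it holds for all centrally symmetric bodies.

\appendix

\section{Omitted proofs from Section~\ref{sec:bc}}\label{app:bc}

\begin{proof}[Proof of Corollary~\ref{cor:knapsack}]
Each $x\in\{0,\dots,U\}^n$ satisfies $a^Tx\equiv b\pmod q$ with probability $1/q$. So the system is feasible with probability at most $2^{-n}$.

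Let $\rho=\sqrt n/(100U)$. For $p\not\equiv0\pmod q$, the vector $pa$ is uniform modulo $q$. The ball of radius $q\rho$ around the origin contains at most as many integer points as the volume of the ball of radius $q\rho+\sqrt n/2\le 2q\rho$. This volume is at most $(2q\rho\sqrt{2\pi e/n})^n\le(0.09\,q/U)^n$. By a union bound over the residues $p$, except with probability $q(0.09/U)^n\le2\cdot0.36^n$, every such vector $pa/q$ is at distance at least $\rho$ from $\Z^n$. Suppose this is so.

Let $X$ be the point of the LP relaxation with $x$ uniform in $[0,U]^n$. On the relaxation, an integer function $\pi^Tx+py+\pi_0$ equals $v^Tx-pb/q+\pi_0$, where $v=\pi+pa/q$. If $q$ does not divide $p$, then $\|v\|_2\ge\rho$. If $q$ divides $p$, then either $v=0$ and the function has a constant integer value, or $\|v\|_2\ge1\ge\rho$. When $\|v\|_2\ge\rho$, the value of the function at $X$ is log-concave with standard deviation at least $U\rho/\sqrt{12}=\Omega(\sqrt n)$. The relaxation is thus $\Omega(\sqrt n)$-spread, and Theorem~\ref{thm:main} applies.
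\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lenstra}]
Choose coordinates in which $E$ is the unit ball. The function selected at a node is primitive on the lattice of that node, since otherwise a fraction of it would vary less. So every node $F$ is the affine hull of its integer points. Every node meets $E_\varepsilon$, so $E\cap F$ is a ball of radius at least $\sqrt{1-(1-\varepsilon)^2}\ge\sqrt\varepsilon$. No node is a single point, because the interior of $E$ contains no integer point. The tree therefore has depth less than $n$.

The given refutation also refutes the relative interior of $E\cap F$. By Corollary~\ref{cor:ellipsoid}, the selected function $g$ varies by at most $w_0=O((\log2S)^{18})$ on $E\cap F$. Put $\omega=\lceil w_0/\sqrt\varepsilon\rceil$. Consecutive subspaces $F\cap\{g=i\}$ are at distance at least $2\sqrt\varepsilon/w_0\ge2/\omega$, so $F$ has at most $\omega+1$ children.

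We count nodes by a standard argument from lattice enumeration (compare~\cite{Klein00}). Among the subspaces $F\cap\{g=i\}$, call one that is closest to the center of $E\cap F$ \emph{central}. Every other one is at distance at least $1/\omega$ from that center. By the Pythagorean theorem, moving to a noncentral child increases the squared distance from the origin by at least $1/\omega^2$, and moving to a central child does not decrease it. All nodes meet the unit ball, so a path from the root takes at most $\omega^2$ noncentral steps. A node is determined by its depth and by the positions and choices of these steps. There are thus at most $n\,(1+n(\omega+1))^{\omega^2}=n^{\poly(\log2S,\,1/\varepsilon)}$ nodes.
\end{proof}

\end{document}
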